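\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\{0,1\}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Extended formulations of size $(2-\varepsilon)^n$ for all 0/1 polytopes
using value disjunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every 0/1 polytope in $\R^n$ has an extended formulation with
$O(2^{cn})$ inequalities, where $c<1$ is an absolute constant. This solves a
problem of Hrube\v s and Talebanfard, who gave the bound $O(2^n/n)$.

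The construction is based on the value disjunctions of K\"oppe, Louveaux and
Weismantel. The variables are divided into two blocks, and new binary variables
indicate the values of certain maps on these blocks. The main step finds a small
family of such maps that serves all valid inequalities at once.

As an application, the convex hull of any set of integer points in a box with
$N$ integer points has an extended formulation of size $O(N^{c'})$, where $c'<1$
is independent of the dimension.
\end{abstract}

\section{Introduction}

The convex hull of a set $X\subseteq\B^n$ can always be written with one
nonnegative multiplier for each point of $X$. This takes up to $2^n$
inequalities. For many structured sets, well-chosen additional variables give a
far smaller description. We ask how much can be saved when nothing at all is
known about $X$.

\begin{definition}[Extension complexity]
An \emph{extended formulation} of a polytope $P\subseteq\R^n$ is a system of
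linear equations and inequalities in variables $(x,y)$ whose solution set
projects onto $P$. Its \emph{size} is the number of inequalities. The least
possible size is denoted by $\xc(P)$.
\end{definition}

Much is known about lower bounds. Fiorini, Massar, Pokutta, Tiwary and de Wolf
\cite{FMPTW} found explicit 0/1 polytopes in $\R^n$ with extension complexity
$2^{\Omega(\sqrt n)}$, and G\"o\"os, Jain and Watson \cite{GJW} reached
$2^{\Omega(n/\log n)}$. Rothvo\ss{} \cite{Rothvoss} showed by counting that some
0/1 polytopes need size $2^{(1-o(1))n/2}$; see also \cite{AKW}.

In the other direction, Hrube\v s and Talebanfard \cite{HT} observed that size
$O(2^n/n)$ always suffices. The factor $n$ corresponds to the saving that
biclique covers give for edge polytopes \cite{FKPT}. They also showed that size
$O(2^{n/2})$ suffices for some polytope whose 0/1 points are exactly those of
$X$, though this polytope need not be $\conv X$. They posed the problem whether
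every 0/1 polytope has extension complexity $O(2^{cn})$ for some $c<1$. To our
knowledge, $O(2^n/n)$ has remained the best general bound.

It is convenient to describe an additional variable by its values on $X$. A
\emph{slack} of $X$ is an affine function $s\colon\R^n\to\R$ that is nonnegative
on $X$. A family $\Phi$ of nonnegative functions on $X$ \emph{generates} $s$ if
$s|_X$ is a nonnegative linear combination of members of $\Phi$. By the
factorization argument of Yannakakis \cite{Yannakakis},
\begin{equation}\label{eq:yannakakis}
 \xc(\conv X)\le|\Phi|\qquad\text{if $\Phi$ generates all slacks of $X$.}
\end{equation}
Indeed, describe $\conv X$ by finitely many inequalities $s_i(x)\ge0$ and write
$s_i|_X=\sum_\varphi\lambda_{i\varphi}\varphi$ with $\lambda_{i\varphi}\ge0$. The
projection of the system
$s_i(x)=\sum_\varphi\lambda_{i\varphi}y_\varphi$, $y\ge0$, is convex, contains
$X$, and is contained in $\conv X$.

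We shall often use the classical fact \cite{Muroga} that, for $n\ge2$,
\begin{equation}\label{eq:threshold}
 \text{at most $2^{n^2}$ subsets of $\B^n$ are cut out by open or closed halfspaces.}
\end{equation}
We write $[E]$ for the indicator of a condition $E$. The following example shows
that dividing the variables into two blocks already saves more than any power
of~$n$.

\begin{example}\label{ex:sqrt}
Let $n\ge9$ and $m=\lfloor\sqrt n\rfloor-1$. Write $x=(u,v)$ with $u\in\B^m$,
and let $X_v=\{u:(u,v)\in X\}$. A slack has the form $s(u,v)=f(u)+g(v)$. With
$\ell(v)=\min_{X_v}f$, we have on $X$
\begin{equation}\label{eq:split}
 s(u,v)=\bigl(f(u)-\ell(v)\bigr)+\bigl(g(v)+\ell(v)\bigr).
\end{equation}
The second term is nonnegative and depends only on $v$. It is generated by the
$2^{n-m}$ indicators of the values of $v$. With $T_t=\{u'\in\B^m:f(u')\le t\}$,
the first term equals
\[
 \int_{\R}\bigl[u\notin T_t\text{ and }X_v\cap T_t\ne\emptyset\bigr]\,dt .
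\]
By \eqref{eq:threshold}, at most $2^{m^2}\le2^{n-m}$ different integrands occur
over all $f$ and $t$. Hence $\xc(\conv X)\le8\cdot2^{n-\sqrt n}$.
\end{example}

For an exponential saving, the block needs linear size, and then its halfspaces
are too many to list. Our main result overcomes this obstacle.

\begin{theorem}\label{th:main}
There are absolute constants $\delta>0$ and $C$ such that, for every $n$ and
every nonempty $X\subseteq\B^n$, all slacks of $X$ are generated by one family of
at most $C\,2^{(1-\delta)n}$ functions $X\to\B$. In particular,
\[
 \xc(\conv X)\le C\,2^{(1-\delta)n}.
\]
\end{theorem}

The proof gives $\delta=2^{-218}$, and we have not tried to optimize this value.
The best possible exponent lies between $1/2$ and $1-\delta$; we do not
determine it.

Our starting point is the \emph{value disjunction} of K\"oppe, Louveaux and
Weismantel \cite{KLW}. They assign a binary variable to each value that a block
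of variables contributes to the constraints. Their structure theorem describes
the convex hull by linking polyhedra for the blocks and an aggregated polyhedron
for the values. Identity \eqref{eq:split} is a splitting of this kind, written
for slacks, with a linking part followed by an aggregated part. For branching,
they also propose to take the values of a simplified constraint in place of the
true one. We combine these two ideas. Since $X$ comes without constraints, we
have to construct the simplified values ourselves, and we have to correct the
resulting error exactly.

For the correction, points that are not nearly tight for the same inequality
share a variable. This idea comes from the work of Shitov \cite{Shitov} on
polygons and of Kwan, Sauermann and Zhao \cite{KSZ} on polytopes of fixed
dimension. Further tools are credited where they are used.

In Section~2 we extend \eqref{eq:split} to the situation where the aggregated
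part is negative at one value. In Section~3 we construct a small family of
partitions of a block such that each slack varies little on the cells of one of
them. Theorem~\ref{th:main} is proved in Section~4. Section~5 applies it to
general bounded integer variables.

\section{Value disjunctions with an exceptional value}

Let $\{1,\dots,n\}$ be divided into two blocks $I$ and $J$. We write points as
$x=(u,v)\in\B^I\times\B^J$ and affine functions as $s(u,v)=f(u)+g(v)$, with $f$
linear and $g$ affine.

\begin{definition}
Let $p$ be a map on a subset $Z\subseteq X$. The \emph{value variables} of $p$ on
$Z$ are the indicators of the sets $\{x\in Z:p(x)=r\}$ for $r\in p(Z)$.
\end{definition}

The value variables generate every nonnegative function on $Z$ that depends only
on $p$. Functions on $Z$ are always extended to $X$ by zero. Thus, to generate a
slack, we may partition $X$ and treat each piece separately.

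The simplest pieces lie in a \emph{box} $A\times A'\subseteq\B^I\times\B^J$ on
all of which $s$ is nonnegative. There,
\begin{equation}\label{eq:box}
 s(u,v)=\bigl(f(u)-\min\nolimits_Af\bigr)+\bigl(g(v)+\min\nolimits_Af\bigr)
\end{equation}
is the sum of a nonnegative function of $u$ and a nonnegative function of $v$.
The next lemma allows a lower estimate $\ell$ in \eqref{eq:split}, even one that
makes the aggregated part negative at one value $v_0$.

\begin{lemma}[Structure lemma]\label{lem:structure}
Let $s=f+g$ be a slack of $X$, let $\emptyset\ne Z\subseteq X$, and let $V$ be
the projection of $Z$ to $\B^J$. Let $\ell\colon V\to\R$ satisfy
$\ell(v)\le f(u)$ for all $(u,v)\in Z$. Fix $v_0\in V$, put
$\lambda=\max\{0,-g(v_0)-\ell(v_0)\}$, and suppose that
\begin{equation}\label{eq:margin}
 g(v)+\ell(v)\ge\lambda\,[\ell(v)\ne\ell(v_0)]\qquad
 \text{for all }v\in V\setminus\{v_0\}.
\end{equation}
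Then $s|_Z$ is generated by the value variables of $(u,\ell(v))$ on $Z$, the value
variables of $v$ on $Z$, and the single function
$[(u,v_0)\in Z,\ v\ne v_0]$ on $Z$.
\end{lemma}

\begin{proof}
Let $e(u)=[(u,v_0)\in Z]$ and $e'(v)=[\ell(v)\ne\ell(v_0)]$. On $Z$ we define
\begin{align*}
 \alpha&=f(u)-\ell(v)+\lambda e'(v)-\lambda e(u),\\
 \beta&=g(v)+\ell(v)-\lambda e'(v)+\lambda[v=v_0].
\end{align*}
Then $s=\alpha+\beta+\lambda\bigl(e(u)-[v=v_0]\bigr)$. On $Z$, the equation
$v=v_0$ implies $e(u)=1$. Hence $e(u)-[v=v_0]$ is the last function in the
statement.

The function $\beta$ depends only on $v$. It is nonnegative at $v_0$ by the choice
of $\lambda$, and elsewhere by \eqref{eq:margin}.

The function $\alpha$ depends only on $(u,\ell(v))$. Since $f(u)\ge\ell(v)$, its
sign needs checking only if $\lambda>0$, $e(u)=1$ and $e'(v)=0$. In that case
$\alpha=f(u)-\ell(v_0)-\lambda=s(u,v_0)\ge0$.
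\end{proof}

To use the lemma, we must distribute the exceptional values over groups that
contain at most one each. The groups have to come from a small family that is
independent of the slack. We obtain them by two-level hashing, as in Fredman,
Koml\'os and Szemer\'edi \cite{FKS}.

\begin{lemma}\label{lem:groups}
Let $n\ge2$ and $1\le h\le2^n$ be integers. Let $\cH$ be a family of at most
$2^{n^3}$ subsets of a finite set $Y$, each of size at most $h$. Then there is a
family $\cG$ of subsets of $Y$, called groups, with the following properties.
\begin{itemize}
\item[(a)] $|\cG|\le8n^9h$, and each point lies in at most $2n^3$ groups.
\item[(b)] For each $H\in\cH$, the set $Y$ can be partitioned into groups that
 contain at most one point of $H$ each.
\end{itemize}
\end{lemma}

\begin{proof}
Put $t=2n^3$. Color the points of $Y$ independently and uniformly with $h$
colors. A given $H$ has $t$ or more points of a given color with probability at
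most $\binom ht h^{-t}\le1/t!\le2^{-t}$. There are at most $2^{n^3+n}<2^t$ pairs
of a set and a color. So we can fix a coloring in which every $H\in\cH$ has fewer
than $t$ points of every color.

A uniformly random map $Y\to\{1,\dots,t^2\}$ is injective on a given set of fewer
than $t$ points with probability at least $1/2$. By the same union bound, there
are maps $p_1,\dots,p_t$ such that, for every $H$ and every color, some $p_j$ is
injective on the points of $H$ with that color.

Let $\cG$ consist of the nonempty intersections of a color class with a fiber of
some $p_j$. This gives (a). For (b), split each color class by a map that is
injective on its points from $H$.
\end{proof}

We shall apply Lemma~\ref{lem:structure} to pieces $Z=X\cap(A\times G)$, where
$A\subseteq\B^I$ and $G$ belongs to a family $\cG$ of groups in $\B^J$. Let
$\Psi(A,\cG)$ consist of the following functions on $X$:
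\begin{align*}
 &[u\in A,\ v=v_0] &&\text{for }v_0\in\B^J,\\
 &[u\in A,\ (u,v_0)\in X,\ v\in G\setminus\{v_0\}] &&\text{for }v_0\in G\in\cG.
\end{align*}
This family contains the functions of the second and third kind in
Lemma~\ref{lem:structure} for all pieces with the given $A$. By
Lemma~\ref{lem:groups}(a),
\begin{equation}\label{eq:psi}
 |\Psi(A,\cG)|\le(1+2n^3)\,2^{|J|}.
\end{equation}

\section{A small family of partitions}

In this section we construct the sets $A$. They are the cells of partitions of
$\B^I$, and the cell containing $u$ serves as the simplified value of the block.

\begin{definition}
For a partition $\cA$ of $\B^I$ and an affine function $f$ on $\R^I$, the
\emph{oscillation} of $f$ is
\[
 \|f\|_{\cA}=\max_{A\in\cA}\ \bigl(\max\nolimits_Af-\min\nolimits_Af\bigr).
\]
\end{definition}

The oscillation is a seminorm. We first show that one dense set on which $f$
varies little yields a partition of the whole cube. The proof is Ruzsa's covering
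argument \cite{Ruzsa} with binomial weights. Closely related arguments bound the
number of subset sums of a concentrated vector in the work of Nederlof,
Pawlewicz, Swennenhuis and W\k{e}grzycki \cite{NPSW} and of Jain, Sah and Sawhney
\cite{JSS}.

\begin{lemma}\label{lem:cover}
Let $B\subseteq\B^m$ have $\rho2^m>0$ elements, and let $k\ge1$ be an integer.
There is a partition $\cA$ of $\B^m$ with at most
$\rho^{-2k}\bigl(\frac{k+2}{k+1}\bigr)^m$ cells such that
$\|f\|_\cA\le2k\,(\max_Bf-\min_Bf)$ for every linear function $f$.
\end{lemma}

\begin{proof}
Let $S=B+\dots+B$ be the sumset with $k$ summands. Choose a maximal set
$M\subseteq\B^m$ for which the translates $z+S$, $z\in M$, are pairwise disjoint.
For each $u\in\B^m$ there is a $z\in M$ such that $u+S$ meets $z+S$. Put $u$ into
the cell of one such $z$. Then $u-z$ is a sum of $k$ differences of points of
$B$. This proves the bound on $\|f\|_\cA$.

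It remains to estimate $|M|$. Let $\nu_j$ be the distribution of the sum of $j$
independent uniform points of $\B^m$. Then $\nu_k(S)\ge\rho^k$. For $z\in\B^m$
and $y\in\{0,\dots,k\}^m$ we have
\[
 \frac{\nu_k(y)}{\nu_{k+1}(y+z)}
 =\prod_{i:\,z_i=0}\frac{2(k+1-y_i)}{k+1}\ \prod_{i:\,z_i=1}\frac{2(y_i+1)}{k+1}.
\]
Under $\nu_k$, the factors are independent and have mean $\frac{k+2}{k+1}$. The
Cauchy--Schwarz inequality gives
\[
 \rho^{2k}\le\nu_k(S)^2
 \le\nu_{k+1}(z+S)\sum_{y\in S}\frac{\nu_k(y)^2}{\nu_{k+1}(y+z)}
 \le\nu_{k+1}(z+S)\Bigl(\frac{k+2}{k+1}\Bigr)^m.
\]
Summing over $z\in M$ and using disjointness proves the claim.
\end{proof}

Suppose now that a slack is small on many points of a set $Y$. The set of these
points depends on the slack, and there may be too many such sets to list. Instead
we record only the sum of a few of the points. As the slack is nonnegative on
$Y$, it is small at every point that occurs in any representation of this sum by
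the same number of points of $Y$. This is a discrete counterpart of the regions
of Macbeath \cite{Macbeath}.

\begin{theorem}\label{th:partitions}
Let $n\ge2$ and $k\ge32$ be integers, let $Y\subseteq\B^n$, and let
$I\subseteq\{1,\dots,n\}$ have $m\ge1$ elements. There is a family $\cP(Y,I,k)$
of at most $3n^22^{m/k}$ partitions of $\B^I$, each with at most $2^{3m/k}$
cells, that has the following property.

If $s=f+g$ is a slack of $Y$ and $s\le t$ on at least $2^{n-m/k^4}$ points of
$Y$, then
\[
 \|f\|_\cA\le2k^4t\qquad\text{for some }\cA\in\cP(Y,I,k).
\]
\end{theorem}

\begin{proof}
Let $J$ be the complement of $I$, which may be empty. For $v\in\B^J$ let
$Y_v=\{u:(u,v)\in Y\}$. Put
\[
 \beta=2^{-m/k^4},\qquad q=k^3,\qquad r=\frac{\beta^q\,2^{qm}}{2(q+1)^m}.
\]
A \emph{sample} is a tuple $(v,u_1,\dots,u_q)\in\B^J\times(\B^I)^q$. We call it
\emph{rich} if $u_1+\dots+u_q$ has at least $r$ representations as an ordered sum
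of $q$ points of $Y_v$. This notion depends on $Y$ but not on a slack. A sample
\emph{lies in} a set $H$ if $(u_i,v)\in H$ for all $i$.

Let $H\subseteq Y$ have at least $\beta2^n$ points. By Jensen's inequality, a
uniformly random sample lies in $H$ with probability at least $\beta^q$. For each
$v$ there are at most $(q+1)^m$ possible sums. Hence the sample lies in $Y$
without being rich with probability at most $(q+1)^mr\,2^{-qm}=\beta^q/2$. It is
therefore rich and lies in $H$ with probability at least $\beta^q/2$.

Draw $\lceil2n^2\beta^{-q}\rceil\le3n^22^{m/k}$ independent samples. The
probability that none of them is rich and lies in $H$ is at most
$e^{-n^2}<2^{-n^2}$. By \eqref{eq:threshold}, we can fix a list of at most
$3n^22^{m/k}$ rich samples such that, for every set $H=\{x\in Y:s(x)\le t\}$ with
$|H|\ge\beta2^n$, one of them lies in $H$.

For a sample on this list, let $B\subseteq Y_v$ be the set of all points that
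occur in some representation of its sum. Since $|B|^q\ge r$, the density of $B$
in $\B^I$ is at least $\beta\,\bigl(2(q+1)^m\bigr)^{-1/q}$. We put the partition
that Lemma~\ref{lem:cover} assigns to $B$ and $k$ into $\cP(Y,I,k)$. The binary
logarithm of its number of cells is at most
\[
 \frac{2m}{k^3}+\frac2{k^2}+\frac{2m\log_2(k^3+1)}{k^2}+\frac{m\log_2e}{k+1}
 \le(0.01+0.07+0.94+1.45)\,\frac mk<\frac{3m}k,
\]
where we used $k\ge32$ and $m\ge1$.

Finally, let $s$ and $t$ be as in the statement. Take a sample from the list that
lies in $\{x\in Y:s(x)\le t\}$. Every representation $b_1+\dots+b_q$ of its sum
satisfies
\[
 \sum_{i=1}^qs(b_i,v)=\sum_{i=1}^qs(u_i,v)\le qt,
\]
and all terms on the left are nonnegative. Thus $0\le s(b,v)\le qt$ for every
$b\in B$. It follows that $\max_Bf-\min_Bf\le qt$, and Lemma~\ref{lem:cover}
gives $\|f\|_\cA\le2kqt=2k^4t$.
\end{proof}

\section{The extended formulation}

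We now prove Theorem~\ref{th:main}, with the constants of
Table~\ref{tab:constants}. The notation $O^*$ suppresses factors that are bounded
by a fixed polynomial in $n$.

\begin{table}[ht]
\caption{The constants of the construction}\label{tab:constants}
\begin{center}
\begin{tabular}{lll}
\toprule
Constant & Value & Relation used\\
\midrule
$k$ & $2^5$ & $k\ge32$\\
$a$ & $2^{-21}$ & $a=1/(2k^4)$\\
$\mu$ & $2^{-31}$ & $267\mu\le a/2$\\
$b$ & $2^{-51}$ & $b=\mu/k^4$\\
$K$ & $2^{54}$ & $3/K\le b/2$\\
$d$ & $2^{-217}$ & $d=1/(2K^4)$\\
$\Gamma$ & $2^{240}$ & $\Gamma=16k^4K^4$\\
\bottomrule
\end{tabular}
\end{center}
\end{table}

By appending zero coordinates, we may assume that $n$ is a positive multiple of
$2^{51}$. This changes only the constant $C$. If $|X|<2^{(1-b)n}$, the indicators
of the single points suffice. So let $|X|\ge2^{(1-b)n}$.

For a slack $s$, list its values on $X$ in nondecreasing order, with
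multiplicities. Let
\[
 \tau=\text{the value in position }2^{(1-a)n},\qquad
 \sigma=\text{the value in position }2^{(1-b)n}.
\]
Then $0\le\tau\le\sigma$. At least $2^{(1-a)n}$ points of $X$ satisfy $s\le\tau$,
and fewer than that many satisfy $s<\tau$. The same holds for $\sigma$ and
$2^{(1-b)n}$.

We distinguish three cases for $s$. For each case we construct a generating
family that depends only on $X$.

\paragraph{Case 1: The two levels are comparable.}
Here we treat all slacks with $\sigma\le\Gamma\tau$.

Let $I$ be the block of the first $m=\mu n$ coordinates, let $J$ be its
complement, and let $\cP=\cP(X,I,k)$. For each $\cA\in\cP$, choose a set $W_\cA$
of linear functions on $\R^I$ that is a $2^{-262}$-net of the unit ball of
$\|\cdot\|_\cA$, with distances measured in this seminorm. The usual volume
argument, in the quotient by the kernel of the seminorm, allows
$|W_\cA|\le(1+2^{263})^m\le2^{264m}$.

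For a slack $s$, consider the set
\[
 H_s=\{v\in\B^J:\ s(u,v)<\tau\text{ for some }(u,v)\in X\}.
\]
It has fewer than $2^{(1-a)n}$ elements. By \eqref{eq:threshold} there are at most
$2^{n^2}$ such sets. Lemma~\ref{lem:groups} provides a family $\cG$ of
$O^*(2^{(1-a)n})$ groups in $\B^J$ for them.

For a cell $A$ and a linear function $w$, put
\[
 \ell_{A,w}(v)=\min\{w(u):u\in A,\ (u,v)\in X\}
\]
whenever this set is nonempty. Let $\Phi_1$ consist of the following functions,
for all $A\in\cA\in\cP$:
\begin{itemize}
\item the value variables of $(u,\ell_{A,w}(v))$ on $X\cap(A\times G)$, for all
 $w\in W_\cA$ and $G\in\cG$;
\item the members of $\Psi(A,\cG)$.
\end{itemize}
For fixed $\cA$, $w$ and $G$, the first item contributes at most
$\sum_{A\in\cA}|A|^2\le4^m$ functions. Together with \eqref{eq:psi}, this gives
\begin{align*}
 |\Phi_1|&=O^*\bigl(2^{m/k+264m+2m}\,2^{(1-a)n}+2^{4m/k}\,2^{n-m}\bigr)\\
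 &=O^*\bigl(2^{(1-a/2)n}+2^{(1-\mu/2)n}\bigr).
\end{align*}

Let $s=f+g$ satisfy $\sigma\le\Gamma\tau$. Since $bn=m/k^4$,
Theorem~\ref{th:partitions} applies with $t=\sigma$. It yields $\cA\in\cP$ with
$\|f\|_\cA\le L$, where $L=2k^4\Gamma\tau=2^{261}\tau$. Hence some $w\in W_\cA$
satisfies $\|f-Lw\|_\cA\le\tau/2$. If $\tau=0$, any $w$ will do. For each cell
$A$, put $\kappa_A=\min_A(f-Lw)$, so that
\begin{equation}\label{eq:net}
 \kappa_A+Lw(u)\le f(u)\le\kappa_A+Lw(u)+\tau/2\qquad\text{for }u\in A.
\end{equation}

Partition $\B^J$ into groups with at most one point of $H_s$ each. Consider a
nonempty piece $Z=X\cap(A\times G)$, where $A\in\cA$ and $G$ is one of these
groups. Let $V$ be its projection to $\B^J$. Let $v_0$ be the point of
$V\cap H_s$ if there is one, and any point of $V$ otherwise. We apply
Lemma~\ref{lem:structure} with $\ell=\kappa_A+L\ell_{A,w}$.

The left inequality in \eqref{eq:net} gives $\ell(v)\le f(u)$ on $Z$. If $u$
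attains the minimum defining $\ell_{A,w}(v)$, the right inequality gives
\[
 g(v)+\ell(v)\ge s(u,v)-\tau/2.
\]
For $v=v_0$ this shows that $\lambda\le\tau/2$. For $v\ne v_0$ we have
$v\notin H_s$, so $s(u,v)\ge\tau$ and $g(v)+\ell(v)\ge\tau/2$. Thus
\eqref{eq:margin} holds. Since $\ell$ is a function of $\ell_{A,w}$, the family
$\Phi_1$ generates $s$ on every piece, and hence on $X$.

\paragraph{Case 2: Every cell has few exceptional values.}
From now on, $I$ and $J$ are the first and second halves of the coordinates. Let
$\cP_I=\cP(X,I,k)$ and $\cP_J=\cP(X,J,k)$. The partitions in these families have
$O^*(2^{2n/k})=O^*(2^{n/16})$ cells in total.

Since $an=(n/2)/k^4$, Theorem~\ref{th:partitions} applies with $t=\tau$. For each
slack $s=f+g$, we fix $\cA\in\cP_I$ and $\cA'\in\cP_J$ such that
\begin{equation}\label{eq:firstcells}
 \|f\|_\cA\le2k^4\tau,\qquad\|g\|_{\cA'}\le2k^4\tau.
\end{equation}
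For a cell $A\subseteq\B^I$, define
\begin{align*}
 Y_A&=\{v\in\B^J:\ (u,v)\in X\text{ for some }u\in A\},\\
 H_{A,s}&=\{v\in Y_A:\ g(v)+\min\nolimits_Af<0\}.
\end{align*}
For a cell $A'\subseteq\B^J$, the subsets $Y_{A'}$ and $H_{A',s}$ of $\B^I$ are
defined with the roles of the blocks exchanged. Put
$h=\lceil2^{n/2-dn}\rceil$.

Case~2 consists of the slacks for which $|H_{A,s}|\le h$ for all $A\in\cA$, or
$|H_{A',s}|\le h$ for all $A'\in\cA'$. We describe the construction for the first
alternative. The second is symmetric.

Each $H_{A,s}$ is the intersection of $Y_A$ with a halfspace. By
\eqref{eq:threshold}, fewer than $2^{n^3}$ such sets occur over all cells and
slacks. Apply Lemma~\ref{lem:groups} to those of size at most $h$, obtaining a new
family $\cG$ of $O^*(h)$ groups in $\B^J$. Let $\Phi_2$ contain
\begin{itemize}
\item the functions $[u=u_0,\ v\in G]$ for $u_0\in\B^I$ and $G\in\cG$;
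\item the members of $\Psi(A,\cG)$ for all cells $A$ of all partitions in $\cP_I$;
\end{itemize}
together with their counterparts for the second alternative. The functions in the
first item do not depend on a partition. Therefore
\[
 |\Phi_2|=O^*\bigl(2^{n/2}h+2^{n/16}\,2^{n/2}\bigr)=O^*\bigl(2^{(1-d)n}\bigr).
\]

Given $s$ and a cell $A\in\cA$, partition $\B^J$ into groups $G$ with at most one
point of $H_{A,s}$ each. On a nonempty piece $X\cap(A\times G)$, apply
Lemma~\ref{lem:structure} with the constant function $\ell=\min_Af$. Take for
$v_0$ the point of $G\cap H_{A,s}$ if there is one, and any point of $G\cap Y_A$
otherwise. Condition \eqref{eq:margin} holds by the definition of $H_{A,s}$. As
$\ell$ is constant, the value variables of $(u,\ell(v))$ belong to the first item.
Hence $\Phi_2$ generates $s$.

\paragraph{Case 3: The remaining slacks.}
Now $\sigma>\Gamma\tau$, and there are cells $A\in\cA$ and $A'\in\cA'$ with
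$|H_{A,s}|>h$ and $|H_{A',s}|>h$. We use these two large sets to obtain partitions
with far fewer cells.

Let $\cQ_J$ be the union of the families $\cP(Y_A,J,K)$ over all cells $A$ of all
partitions in $\cP_I$. Here Theorem~\ref{th:partitions} is applied in the cube
$\B^J$, with all of $J$ as the block. Define $\cQ_I$ symmetrically. These families
do not depend on $s$, and
\[
 |\cQ_I\times\cQ_J|=O^*\bigl(2^{n/8+n/K}\bigr).
\]
Each pair in $\cQ_I\times\cQ_J$ divides $\B^n$ into at most $2^{3n/K}$ boxes, the
products of its cells. We call such a division a \emph{grid}.

The function $v\mapsto g(v)+\max_Af$ is a slack of $Y_A$. By
\eqref{eq:firstcells}, it is at most $2k^4\tau$ on $H_{A,s}$. This set has more
than $2^{n/2-dn}$ points, and $dn=(n/2)/K^4$. So Theorem~\ref{th:partitions} gives
a partition in $\cQ_J$ on which $g$ has oscillation at most $4k^4K^4\tau$. The
same argument applies to $f$ and $\cQ_I$. Consequently, there is a grid such that
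\begin{equation}\label{eq:grid}
 \max_Qs-\min_Qs\le\omega\quad\text{for each of its boxes }Q,
 \qquad\text{where }\omega=8k^4K^4\tau<\sigma/2.
\end{equation}

We next define the variables for an arbitrary grid. Call a box $Q$ \emph{light} if
$|X\cap Q|<2^{(1-b)n}$, and \emph{heavy} otherwise. Let $R$ be the set of points
of $X$ in light boxes. Then
\[
 |R|\le2^{3n/K}\,2^{(1-b)n}\le2^{(1-b/2)n}.
\]
There are fewer than $2^{n^3}$ grids. Apply Lemma~\ref{lem:groups} to their sets
$R$, with ground set $X$. This gives $O^*(2^{(1-b/2)n})$ groups, shared by all
grids. For each grid, fix a partition of $X$ into groups with at most one point of
$R$ each. Let $\pi(x)$ be the point of $R$ in the group of $x$, if there is one.
In particular, $\pi(x)=x$ for $x\in R$.

Let $\Phi_3$ consist of the indicators of all groups and, for each grid, of
\begin{itemize}
\item[(i)] the value variables of $x_I$ and those of $x_J$ on $X\cap Q$, for each
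 box $Q$;
\item[(ii)] the value variables of $\pi(x)_I$ and those of $\pi(x)_J$ on
 $\{x\in X\setminus R:\pi(x)\in Q\}$, for each box $Q$;
\item[(iii)] the indicator of the set where $\pi$ is undefined.
\end{itemize}
Here $x_I$ and $x_J$ denote the two blocks of $x$. Each grid contributes at most
$1+4\cdot2^{n/2+3n/K}$ functions. Thus
\[
 |\Phi_3|=O^*\bigl(2^{(1-b/2)n}+2^{5n/8+4n/K}\bigr)=O^*\bigl(2^{(1-b/2)n}\bigr).
\]

Return to the slack $s$ and a grid satisfying \eqref{eq:grid}. A heavy box
contains a point with $s\ge\sigma$. So $s\ge\sigma-\omega>\omega$ on the whole
box. Call a box \emph{cut} if $s$ is negative at one of its points. A cut box is
light, and $s<\omega$ on all of it. Define three functions on $X$ by
\begin{align*}
 s_1(x)&=\begin{cases}
   s(\pi(x))&\text{if $\pi(x)$ is defined and lies in a cut box,}\\
   0&\text{otherwise,}\end{cases}\\[1ex]
 s_2(x)&=\begin{cases}
   \omega-s_1(x)&\text{if }x\notin R,\\
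   0&\text{if }x\in R,\end{cases}\\[1ex]
 s_3(x)&=\begin{cases}
   s(x)-\omega&\text{if $x$ lies in a heavy box,}\\
   s(x)&\text{if $x$ lies in a light box that is not cut,}\\
   0&\text{if $x$ lies in a cut box.}\end{cases}
\end{align*}
Then $s=s_1+s_2+s_3$ on $X$. For $x\notin R$ this is immediate, and for $x\in R$
it follows from $\pi(x)=x$.

The function $s_1$ is nonnegative because $\pi(x)\in X$. It is constant on each
group of the fixed partition, so the group indicators generate it.

Where $\pi$ is undefined, $s_2$ equals $\omega$ and is generated by (iii). On the
set $\{x\in X\setminus R:\pi(x)\in Q\}$, it equals $\omega-s(\pi(x))$ if $Q$ is
cut, and $\omega$ otherwise. In both cases it is an affine function, nonnegative
on all of $Q$, evaluated at $\pi(x)$. By \eqref{eq:box}, the functions (ii)
generate it.

On each set $X\cap Q$, the function $s_3$ agrees with an affine function that is
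nonnegative on all of $Q$. By \eqref{eq:box}, the functions (i) generate it. Hence
$\Phi_3$ generates $s$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
The three cases cover all slacks. The family $\Phi_1\cup\Phi_2\cup\Phi_3$ consists
of indicator functions and has $O^*(2^{(1-d)n})$ members. Taking $\delta=d/2$
absorbs the polynomial factor. The bound on the extension complexity follows from
\eqref{eq:yannakakis}.
\end{proof}

\section{An application: Bounded integer variables}

Consider integer variables with bounds $0\le x_j\le U_j$, where the $U_j$ are
nonnegative integers. A representation by the feasible points needs up to
$N=\prod_j(1+U_j)$ multipliers. Binary expansion alone does not transfer the
saving of Theorem~\ref{th:main}, because rounding each range up to a power of two
can cost more than is gained. A disjunction over subintervals avoids this loss.

\begin{theorem}\label{th:integer}
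Let $C$ and $\delta$ be as in Theorem~\ref{th:main}. Every nonempty set
$X\subseteq\prod_{j=1}^n\{0,\dots,U_j\}$ satisfies
\[
 \xc(\conv X)\le C\,N^{1-\delta/3},\qquad\text{where }N=\prod_{j=1}^n(1+U_j).
\]
\end{theorem}

\begin{proof}
Write $L_j=1+U_j=\sum_{i=1}^{r_j}2^{e_{ji}}$ as a sum of distinct powers of two.
Divide the range of $x_j$ into consecutive intervals of these cardinalities.
Choosing one interval for each $j$ gives a box that is a bijective affine image of
$\B^e$, where $e$ is the sum of the chosen exponents. By Theorem~\ref{th:main}, at
most $C\,2^{(1-\delta)e}$ functions generate all slacks on the part of $X$ in this
box.

These parts partition $X$. Moreover, the proof of \eqref{eq:yannakakis} is valid
for any finite set. Therefore
\[
 \xc(\conv X)\le C\prod_{j=1}^n\sum_{i=1}^{r_j}2^{(1-\delta)e_{ji}}
 \le C\prod_{j=1}^n r_j^{\delta}\,L_j^{1-\delta},
\]
where the second step uses the concavity of $t\mapsto t^{1-\delta}$. Finally,
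$L_j\ge2^{r_j}-1\ge r_j^{3/2}$, so the $j$-th factor is at most
$L_j^{1-\delta/3}$.
\end{proof}

\end{document}
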